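# Optimal self-improvement of weighted bounds for linear operators and their commutators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be any linear operator with $\|T\|_{L^2(w)}\le\varphi([w]_{A_2})$ for all scalar $A_2$ weights. Chung, Pereyra and Pérez bounded the commutators of $T$ under this hypothesis alone. We strengthen their theorem in three ways. First, the $A_2$ characteristic inside $\varphi$ can be replaced by $A_\infty$ characteristics, so that $[w]_{A_2}$ enters only to the power $1/2$. Second, for matrix weights we prove $\|T\|_{L^2(W)}\lesssim [W]_{A_2}^{1/2}\varphi(C[W]_{A_2})$ and a two-weight commutator estimate, both optimal. Third, scalar bounds imply matrix-weighted and two-weight commutator bounds in the multi-parameter setting as well.

## 1. Introduction

Throughout, $T$ is a linear operator on functions on $\mathbb R^n$, and $\varphi$ is a nondecreasing function with
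$$\|T\|_{L^2(w)}\le\varphi([w]_{A_2})\qquad\text{for all }w\in A_2.\tag{H}$$
No kernel is assumed. For real $b\in BMO$ put $T_b^0=T$ and $T^k_b=[b,T_b^{k-1}]$. Let
$$[w]_{A_\infty}=\sup_Q \frac1{w(Q)}\int_QM(w1_Q),\qquad (w)=\max\{[w]_{A_\infty},[w^{-1}]_{A_\infty}\}.$$
Then $(w)\le C_n[w]_{A_2}$, and $[w]_{A_2}$ can be exponentially larger than $(w)$ [HP].

### Known results

Chung, Pereyra and Pérez [CPP] proved that (H) implies
$$\|T_b^k\|_{L^2(w)}\le C^kk!\,[w]_{A_2}^k\,\varphi(C[w]_{A_2})\,\|b\|_{BMO}^k.\tag{1.1}$$
Hytönen and Pérez [HP] replaced the factor $[w]_{A_2}^k$ by $(w)^k$. Extensions to other exponents and bases are in [BMMST].

Isralowitz, Pott and Treil [IPT] obtained two-weight (Bloom) and matrix-weighted commutator bounds, assuming that $T$ is bounded on matrix-weighted spaces. Recently Laukkarinen and Lorist [LL] showed that scalar weighted bounds already imply matrix-weighted and Bloom bounds. Their argument passes through sparse and convex body domination.

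For Calderón–Zygmund operators, the matrix $A_2$ bound is $[W]_{A_2}^{3/2}$ [NPTV], and this is sharp [DPTV]. In several parameters, matrix-weighted bounds are known for particular classes of singular integrals [DKPS, V]. There the natural sparse bound fails even for the strong maximal function [BCOR].

### New results

**Theorem A.** Assume (H). For $w\in A_2$, $k\ge0$ and every $q\ge (w)$,
$$\|T_b^k\|_{L^2(w)}\le C^{k+1}k!\,(w)^k\Big(1+\frac{[w]_{A_2}}q\Big)^{1/2}\varphi(Cq)\,\|b\|_{BMO}^k,\qquad C=C(n).$$

The choice $q=C_n[w]_{A_2}$ recovers (1.1) and its improvement in [HP]. For $\varphi(t)=t^\gamma$, the choice $q=(w)$ replaces their bound $[w]_{A_2}^\gamma(w)^k$ by
$$[w]_{A_2}^{1/2}(w)^{k+\gamma-1/2}.$$
This is smaller by an unbounded factor whenever $\gamma>1/2$.

Write $\langle f\rangle_{r,Q}=(|Q|^{-1}\int_Q|f|^r)^{1/r}$ and $\langle f\rangle_Q=\langle f\rangle_{1,Q}$. For a scalar or matrix function $m(x,y)$, $1<p<\infty$ and $\varepsilon\ge0$, put
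$$[m]_{p,\varepsilon}=\sup_Q\Big\langle x\mapsto\langle m(x,\cdot)\rangle_{(1+\varepsilon)p',Q}\Big\rangle_{(1+\varepsilon)p,Q}.$$
Our central result says that $T$ may be multiplied, in the sense of kernels, by any finite-rank $m$ for which this quantity is finite for some $\varepsilon>0$.

**Theorem B.** Assume (H). Let $1<p<\infty$, $0<\varepsilon\le1$, and $m(x,y)=\sum_{l=1}^du_l(x)v_l(y)$ with $u_l\in L^{(1+\varepsilon)p}_{loc}$ and $v_l\in L^{(1+\varepsilon)p'}_{loc}$. For compactly supported $f\in L^p$,
$$\Big\|\sum_{l=1}^d u_l\,T(v_lf)\Big\|_p\le C\,\varphi(C/\varepsilon)\,[m]_{p,\varepsilon}\|f\|_p,\qquad C=C(n,d,p).$$

For $d\times d$ matrix weights and a matrix symbol $B$, set $\|f\|_{L^p(W)}=\|W^{1/p}f\|_p$ and
$$[W]_{A_p}=\big[W^{1/p}(x)W^{-1/p}(y)\big]_{p,0}^p,$$
$$(W)=\sup_{e\ne0}\max\big\{[|W^{1/p}e|^p]_{A_\infty},\ [|W^{-1/p}e|^{p'}]_{A_\infty}\big\},$$
$$\|B\|_{W_0,W_1}=\big[W_1^{1/p}(x)(B(x)-B(y))W_0^{-1/p}(y)\big]_{p,0}.$$
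It is standard that $(W)\le C[W]_{A_p}^{\max\{1,1/(p-1)\}}$. The last quantity is from [IPT]. For $A_p$ weights it is equivalent to Bloom's weighted BMO norm, with constants depending on the characteristics. The operator $T$ acts on vector functions componentwise.

**Theorem C.** Assume (H) and let $1<p<\infty$. The following hold with $C=C(n,d,p)$.

(i) For $W\in A_p$ and $k\ge 0$,
$$\|T_b^k\|_{L^p(W)}\le C^{k+1}k!\,[W]_{A_p}^{1/p}\,(W)^k\,\varphi\big(C\,(W)\big)\,\|b\|_{BMO}^k.$$
In particular, $\|T\|_{L^2(W)}\le C[W]_{A_2}^{1/2}\varphi(C[W]_{A_2})$.

(ii) If $[W_0]_{A_p},[W_1]_{A_p}\le K$, then
$$\|[B,T]\|_{L^p(W_0)\to L^p(W_1)}\le C\,\varphi\big(CK^{\max\{1,1/(p-1)\}}\big)\,\|B\|_{W_0,W_1}.$$

(iii) For $p=2$, the last bound in (i) and the bound in (ii) are optimal: neither remains true when multiplied by a factor tending to $0$ as the characteristic tends to infinity. For (ii) this is so already for scalar weights.

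Thus the sharp matrix bound $[W]_{A_2}^{3/2}$ holds for *every* operator with a linear scalar $A_2$ bound.

Finally, let $\mathbb R^n=\mathbb R^{n_1}\times\dots\times\mathbb R^{n_\nu}$. A star indicates that cubes are replaced by products of cubes $Q_1\times\dots\times Q_\nu$.

**Theorem D.** Suppose only that $\|T\|_{L^2(w)}\le\varphi([w]_{A_2^*})$ for all scalar $w\in A_2^*$. Let $1<p<\infty$, and let $W,W_0,W_1$ be matrix weights with $A_p^*$ characteristics at most $K$. Then, with $C=C(n,d,p,K)$,
$$\|T\|_{L^p(W)}\le C\varphi(C),\qquad \|[B,T]\|_{L^p(W_0)\to L^p(W_1)}\le C\varphi(C)\,\|B\|^*_{W_0,W_1}.$$

**Scope.** The qualitative boundedness in Theorem C follows from [LL] and [IPT]. To my knowledge, the bounds in Theorems A–C are new, and Theorem D is new even qualitatively. I claim optimality only for $p=2$. For $p\neq2$, Calderón–Zygmund operators satisfy a better bound than C(i) provides; see [JQWX]. The constant in Theorem D is not optimized.

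## 2. Conventions and quoted facts

Cubes have sides parallel to the axes. They are open, except for dyadic cubes and their dilates, which are half-open. Distances are measured in the sup norm. We write $M_rf=\sup_Q1_Q\langle f\rangle_{r,Q}$, $M=M_1$ and $(f,g)=\int fg$.

Operator norms are tested on $L^\infty_c$. By Rubio de Francia's extrapolation theorem, $T$ extends to $L^s(\mathbb R^n)$ for every $1<s<\infty$, also under the hypothesis of Theorem D. We apply $T$ only to functions in these spaces. The transpose of $T$ satisfies (H), since $[w^{-1}]_{A_2}=[w]_{A_2}$.

We use the following facts.

* **(F1)** (Coifman–Rochberg [CR].) For $r>1$, $\langle M_rh\rangle_Q\le C_nr'\operatorname{ess\,inf}_QM_rh$.
* **(F2)** (Fefferman–Stein [FS].) For $1<\lambda<\infty$ and $w\ge0$, $\|Mh\|_{L^\lambda(w)}\le C_n\lambda'\|h\|_{L^\lambda(Mw)}$. Moreover, $M$ maps $L^1(\mathbb R^n;L^s)$ to $L^{1,\infty}(\mathbb R^n;L^s)$ for $1<s<\infty$.
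* **(F3)** (Sharp reverse Hölder inequality [HPR].) $\langle w\rangle_{1+\delta,Q}\le2\langle w\rangle_Q$ for $0<\delta\le2^{-n-1}/[w]_{A_\infty}$.
* **(F4)** (John–Nirenberg; see [CPP, Lemma 2.2].) If $|\tau|\,\|b\|_{BMO}\le c_n$, then $[e^{\tau b}]_{A_2}\le C_n$.

## 3. Inserting an $A_2$ weight

Neugebauer [N] showed that an $A_2$ weight can be inserted between two weights that satisfy a power bump condition. We need a version in which the $A_2$ constant depends linearly on the conjugate of the bump exponent, and on nothing else.

**Lemma 1.** Let $q\ge2$ and $r=q'$. Let $u,\sigma\in L^r_{loc}$ be nonnegative, neither zero a.e., with $L=\sup_Q\langle u\rangle_{r,Q}\langle\sigma\rangle_{r,Q}<\infty$. There is a weight $v$ with
$$[v]_{A_2}\le C_nq,\qquad \sigma\le v,\qquad uv\le u\sigma+3^nL/q .$$

*Proof.* For $h\in L^r$ let $\mathcal Rh=|h|+q^{-1}M_rh$. By (F1), $\langle\mathcal Rh\rangle_P\le C\operatorname{ess\,inf}_PM_rh$ for every cube $P$. Together with the weak type $(1,1)$ of $M$, this gives
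$$\langle\mathcal Rh\rangle_P\le Cq\operatorname*{ess\,inf}_P\mathcal Rh,\qquad \langle\mathcal Rh\rangle_P\le C|P|^{-1/r}\|h\|_r.\tag{3.1}$$

It suffices to consider cubes with rational vertices. With $0/0=0$, define
$$\psi_Q=1+\frac{\mathcal R(u1_{3Q})}{\langle u\rangle_{r,3Q}},\qquad v=\sigma+\frac1q\sup_Q\frac{\langle\sigma\rangle_{r,Q}}{\psi_Q}1_Q .$$
On $Q$ we have $u/\psi_Q\le\langle u\rangle_{r,3Q}$. This gives $uv\le u\sigma+3^nL/q$.

By (3.1),
$$\langle\psi_Q\rangle_Q\le C,\qquad \langle\psi_Q\rangle_P\le Cq\operatorname*{ess\,inf}_P\psi_Q\quad\text{for all }P.\tag{3.2}$$
On $2Q$ we have $\mathcal R(u1_{9Q})\le\mathcal R(u1_{3Q})+C\langle u\rangle_{r,9Q}$. Also $\langle u\rangle_{r,3Q}\le3^n\langle u\rangle_{r,9Q}$. Hence
$$\psi_{3Q}\le C\psi_Q\quad\text{on }2Q.\tag{3.3}$$
The definition of $v$ gives
$$\langle v^{-1}\rangle_P\,\langle\sigma\rangle_{r,Q}\le q\,\langle\psi_Q\rangle_P\quad\text{whenever }P\subset Q.\tag{3.4}$$
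In particular $v^{-1}$ is locally integrable.

Fix $P$. A cube $Q$ that meets $P$ and has $\ell(Q)\le2\ell(P)$ lies in $5P$. Every other cube $Q$ meeting $P$ satisfies $P\subset2Q$. Since $\psi_Q\ge1$, on $P$ we have
$$v\le v_1+v_2,\qquad v_1=\mathcal R(\sigma1_{5P}),\qquad v_2=\frac1q\sup_{Q:\,P\subset2Q}\frac{\langle\sigma\rangle_{r,Q}}{\psi_Q}.$$
By (3.1), (3.4) and (3.2),
$$\langle v^{-1}\rangle_P\langle v_1\rangle_P\le C\langle v^{-1}\rangle_P\langle\sigma\rangle_{r,5P}\le Cq\langle\psi_{5P}\rangle_P\le Cq .$$
If $P\subset2Q$, then (3.4) for $3Q$, (3.3) and (3.2) give, for a.e. $x\in P$,
$$\langle v^{-1}\rangle_P\langle\sigma\rangle_{r,Q}\le3^nq\langle\psi_{3Q}\rangle_P\le Cq\langle\psi_Q\rangle_P\le Cq^2\psi_Q(x).$$
Hence $\langle v^{-1}\rangle_P\,v_2\le Cq$ a.e. on $P$.

Finally, $v<\infty$ a.e. on $\{u>0\}$, so $\langle v^{-1}\rangle_P>0$ for large $P$. The estimates above therefore show that $v$ is locally integrable and that $[v]_{A_2}\le Cq$. ∎

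Applying (H) to $v^{-1}$, we obtain for $u,\sigma,q,L$ as in the lemma and $f,g\in L_c^\infty$:
$$|(Tf,g)|^2\le\varphi(Cq)^2\Big(\|u\sigma\|_\infty+\frac{3^nL}q\Big)\int\frac{|f|^2}\sigma\int\frac{|g|^2}u.\tag{3.5}$$

**Proof of Theorem A.** Let $\delta=2^{-n-1}/(w)$, $r_0=1+\delta/2$ and $w_\tau=we^{\tau b}$. Since $1/r_0\ge1/(1+\delta)+\delta/4$, Hölder's inequality, (F3) and (F4) give
$$\langle w_\tau\rangle_{r_0,Q}\langle w_\tau^{-1}\rangle_{r_0,Q}\le4[w]_{A_2}[e^{4\tau b/\delta}]_{A_2}^{\delta/4}\le C[w]_{A_2}$$
for $|\tau|\le\tau_0:=c_n\delta/(4\|b\|_{BMO})$.

We have $r_0'\le2^{n+3}q$. Apply (3.5) with $u=w_\tau$, $\sigma=w_\tau^{-1}$, and $2^{n+3}q$ in place of $q$. This gives
$$\|T\|_{L^2(w_\tau)}\le C(1+[w]_{A_2}/q)^{1/2}\varphi(Cq),\qquad|\tau|\le\tau_0 .$$

Now use the Coifman–Rochberg–Weiss conjugation, as in [CPP]. For bounded $b$, the operator $T_b^k$ is the $k$th derivative at $0$ of the entire function $z\mapsto e^{zb}Te^{-zb}$. The norm of this function on $L^2(w)$ is $\|T\|_{L^2(w_{2\operatorname{Re}z})}$. Cauchy's estimate on $|z|=\tau_0/2$ proves the theorem. General $b$ follows by truncation and Fatou's lemma. ∎

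For the Hilbert transform $H$ one may take $\varphi(t)=Ct$ [P], and Theorem A gives the bound $[w]_{A_2}^{1/2}(w)^{k+1/2}$. Neither exponent can be lowered, since the total power $k+1$ is sharp [CPP, §4].

## 4. A Schur test

In this section $q\ge6$ is an integer, $1/a=1-3/q$, and constants depend only on $n$. The idea is that in $L^q$, a maximum over $3^q$ choices costs only a factor $3$. For this reason $T$ behaves like a positive operator on sums of $q$ terms.

**Lemma 2.** Let $\rho\ge0$ satisfy $M_a\rho\le1$ on a measurable set $E$. If $h\in L_c^\infty$ and $|h|\le\rho|f|$, then
$$\|1_E\,Th\|_q\le C\varphi(Cq)\|f\|_q .$$

*Proof.* Assume $h\ne0$ and $\|f\|_q=1$. Let $g\in L^\infty_c$ vanish off $E$, with $\|g\|_{q'}=1$. Put $r=(2q)'$ and
$$u=\frac{|g|}{M_rh},\qquad\sigma=\frac{|h|}{2q|g|+M_rg}.$$
These functions are bounded, and $u\sigma\le1/(2q)$ a.e. On any cube $Q$ we have $M_rh\ge\langle h\rangle_{r,Q}$ and $M_rg\ge\langle g\rangle_{r,Q}$. Hence $\langle u\rangle_{r,Q}\langle\sigma\rangle_{r,Q}\le1$. By (3.5) with $2q$ in place of $q$,
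$$|(Th,g)|^2\le C\varphi(Cq)^2\int|h|\big(|g|+q^{-1}M_rg\big)\int|g|\,M_rh .$$
It remains to bound both integrals by $C$.

Since $1/r=1/a+5/(2q)$, we have $M_rh\le M_a\rho\cdot M_{2q/5}f$. Hence $\int|g|M_rh\le\|M_{2q/5}f\|_q\le C$.

Since $\rho\le1$ a.e. on $E$, we have $\int|hg|\le1$. Finally let $\lambda=q'/r$, so that $\lambda'=2q/r\le2q$. As $q'\le a$, we have $M(\rho^{q'})\le1$ on $E$. By (F2),
$$\int|h|M_rg\le\|\rho M_rg\|_{q'}=\big\|M(|g|^r)\big\|^{1/r}_{L^\lambda(\rho^{q'})}\le(C\lambda')^{1/r}\le Cq.\qquad∎$$

**Lemma 3.** Let $0<\theta<1$ and $1/p=(1-\theta)/q+\theta/q'$. Let $U_1,\dots,U_q$ and $V_1,\dots,V_q$ be bounded, compactly supported and everywhere defined. For a cube $Q$, let $I(Q)$ be the set of $t$ such that neither $U_t$ nor $V_t$ vanishes identically on $Q$. Suppose that for all $Q$
$$\Big\langle\sum_{t\in I(Q)}|U_t|^{1/\theta}\Big\rangle_{a,Q}\le1,\qquad\Big\langle\sum_{t\in I(Q)}|V_t|^{1/(1-\theta)}\Big\rangle_{a,Q}\le1 .$$
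Then $\|\sum_tU_tT(V_tf)\|_p\le C\varphi(Cq)\|f\|_p$.

*Proof.* For $0\le\operatorname{Re}z\le1$, with $\operatorname{sgn}0=0$, put
$$U_t^z=\operatorname{sgn}(U_t)|U_t|^{z/\theta},\qquad V_t^z=\operatorname{sgn}(V_t)|V_t|^{(1-z)/(1-\theta)},\qquad S_zf=\sum_tU_t^zT(V_t^zf).$$
Since $T$ is bounded on $L^2$, for simple $f,g$ the function $(S_zf,g)$ is bounded and continuous on the strip, and analytic inside it.

Let $\operatorname{Re}z=0$. For $J\subset\{1,\dots,q\}$, let $E_J$ be the set of $x$ with $\{t:U_t(x)\ne0\}=J$. On $E_J$, treating real and imaginary parts separately,
$$|S_zf|\le\sum_{t\in J}|T(V_t^zf)|\le2\max_{\eta\in\{\pm1\}^J}\Big|T\Big(\sum_{t\in J}\eta_tV_t^zf\Big)\Big| .$$
The argument of $T$ is dominated by $\rho_J|f|$, where $\rho_J=\sum_{t\in J}|V_t|^{1/(1-\theta)}$.

If $Q$ meets $E_J$, then each $t\in J$ either belongs to $I(Q)$ or has $V_t=0$ on $Q$. Thus $M_a\rho_J\le1$ on $E_J$, and Lemma 2 applies. There are $3^q$ pairs $(J,\eta)$, so
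$$\|S_zf\|_q^q\le 2^q\,3^q\,\big(C\varphi(Cq)\|f\|_q\big)^q .$$

For $\operatorname{Re}z=1$, the same argument applies to the transpose of $S_z$. It bounds $S_z$ on $L^{q'}$ by $C\varphi(Cq)$. Stein's interpolation theorem at $z=\theta$ finishes the proof. ∎

## 5. Proof of Theorem B

Put $\alpha=(1+\varepsilon)p$ and $\beta=(1+\varepsilon)p'$, and normalize $[m]_{p,\varepsilon}=1$.

Multiplying all $u_l$ by one indicator function, and all $v_l$ by another, does not increase $[m]_{p,\varepsilon}$. Also $v_lf\in L^s$ with $1/s=1/p+1/\beta<1$. By truncation and Fatou's lemma, we may therefore assume that $u_l$, $v_l$ and $f$ are bounded. Fix $g\in L_c^\infty$. We must estimate $\sum_l(T(v_lf),u_lg)$.

### Step 1. Local factorization

For a cube $Q$, take an Auerbach basis $(v_{Q,l})_l$ of the span of $v_1,\dots,v_d$ in $L^\beta(Q,dy/|Q|)$. Thus the basis vectors and their coordinate functionals have norm one. Let $u_{Q,l}(x)$ be the coordinates of $m(x,\cdot)$, and pad with zeros to obtain $d$ terms. These functions are bounded, and
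$$m(x,y)=\sum_{l=1}^du_{Q,l}(x)v_{Q,l}(y)\ \text{ a.e. on }Q\times Q,\qquad\langle u_{Q,l}\rangle_{\alpha,Q}\le1,\quad\langle v_{Q,l}\rangle_{\beta,Q}\le1 .$$

### Step 2. Stopping sets

For a bounded open set $\Omega$, let $\mathcal S(\Omega)$ be the family of maximal dyadic cubes $S$ with $9S\subset\Omega$. These cubes partition $\Omega$, and
$$3\ell(S)\le\operatorname{dist}(x,\Omega^c)\le11\ell(S)\qquad(x\in3S).\tag{5.1}$$
In particular the cubes $3S$ have bounded overlap.

By (5.1) we can choose an open cube $\Omega_0\supset\operatorname{supp}g$ so large that $\operatorname{supp}f\subset3S$ for every $S\in\mathcal S(\Omega_0)$ meeting $\operatorname{supp}g$. With a large constant $\Lambda=\Lambda(n,d)$, define recursively $\mathcal S_t=\mathcal S(\Omega_t)$ and
$$h_t=\sum_{S\in\mathcal S_t}1_{3S}\Big(1+\sum_l|u_{3S,l}|^\alpha+\sum_l|v_{3S,l}|^\beta\Big),\qquad\Omega_{t+1}=\{Mh_t>\Lambda\}.$$
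The term indexed by $S$ has integral at most $(2d+1)3^n|S|$.

Suppose $Q$ meets $\Omega_t^c$. By (5.1), every $S\in\mathcal S_t$ for which $3S$ meets $Q$ lies in $3Q$. Hence $\langle h_t\rangle_Q\le C_0:=(2d+1)9^n$. Taking $\Lambda\ge25^nC_0$, we get $\Omega_{t+1}\subset\Omega_t$. Consequently each cube of $\mathcal S_{t+1}$ lies in a cube of $\mathcal S_t$.

Next let $S\in\mathcal S_t$. If $Q$ meets $S$ and $\ell(Q)\ge\ell(S)$, then $25Q$ meets $\Omega_t^c$, so $\langle h_t\rangle_Q\le25^nC_0$. It follows that
$$\Omega_{t+1}\cap S\subset\{M(h_t1_{3S})>\Lambda\},\qquad \int_{3S}h_t\le C|S|.$$
For $\Lambda$ large, $|\Omega_{t+1}\cap S|\le|S|/4$. By iteration, $|\Omega_{t+j}\cap S|\le4^{-j}|S|$.

Again suppose $Q$ meets $\Omega_t^c$. A cube of $\mathcal S_{t+j}$ whose triple meets $Q$ lies in a cube of $\mathcal S_t$ with the same property. Therefore $\langle h_{t+j}\rangle_Q\le C_04^{-j}$. Using this with $t=\tau+1$, and using the definition of $\Omega_{\tau+1}$ for the first term, we obtain
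$$\langle\Sigma_\tau\rangle_Q\le C\ \text{ if $Q$ meets }\Omega_{\tau+1}^c,\qquad\text{where }\Sigma_\tau=\sum_{j\ge0}2^jh_{\tau+j}.\tag{5.2}$$

Let $N(x)=\sup\{t:x\in\Omega_t\}$, which is finite a.e. on $\Omega_0$. The sets $S\cap\{N=t\}$ with $S\in\mathcal S_t$ form a countable partition of $\Omega_0$, up to a null set. By dominated convergence we may assume that $g$ vanishes outside a finite union $G$ of these sets. Let $\mathcal S_t'$ consist of the cubes of $\mathcal S_t$ that meet $G$. Each $\mathcal S'_t$ is finite, and it is empty for large $t$.

### Step 3. A random decomposition

Let $\chi_t(x,y)=\sum_{S\in\mathcal S'_t}1_S(x)1_{3S}(y)$. These functions take values in $\{0,1\}$, decrease in $t$, and vanish for large $t$. Moreover $\chi_0=1$ wherever $g(x)f(y)\neq0$. At such points
$$\sum_{t\ge0}\chi_t(1-\chi_{t+1})=1.$$

Let $\eta_S,\eta'_S$ be independent random signs, and set
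$$U_{t,l}=1_G\Big(\sum_{S\in\mathcal S_t'}\eta_S1_S\,u_{3S,l}\Big)\prod_{S\in\mathcal S'_{t+1}}(1+\eta'_S1_S),$$
$$V_{t,l}=\Big(\sum_{S\in\mathcal S'_t}\eta_S1_{3S}\,v_{3S,l}\Big)\prod_{S\in\mathcal S'_{t+1}}(1-\eta'_S1_{3S}).$$
We have $\mathbb E\,(1+\eta'_S1_S(x))(1-\eta'_S1_{3S}(y))=1-1_S(x)1_{3S}(y)$. Independence therefore gives
$$\mathbb E\sum_lU_{t,l}(x)V_{t,l}(y)=1_G(x)\,m(x,y)\,\chi_t(x,y)\big(1-\chi_{t+1}(x,y)\big)\quad\text{a.e.}$$
Multiply by $g(x)f(y)$ and sum in $t$. The result is an identity between finite sums of tensor products of $L^2$ functions. We may thus apply the bilinear form of $T$ to it:
$$\sum_l(T(v_lf),u_lg)=\mathbb E\sum_l\sum_t\big(T(V_{t,l}f),U_{t,l}g\big).\tag{5.3}$$

Fix $l$ and the signs, and drop $l$ from the notation. The functions $U_t,V_t$ vanish off $\Omega_t$. By bounded overlap,
$$|U_t|^\alpha+|V_t|^\beta\le Ch_t.\tag{5.4}$$
They also have the following separation property:
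$$\text{if neither $U_t$ nor $V_t$ vanishes identically on $Q$, then $25Q$ meets }\Omega_{t+1}^c.\tag{5.5}$$
To see this, suppose that $x,y\in Q$, $U_t(x)V_t(y)\ne0$, and $25Q\subset\Omega_{t+1}$. Then $x\in G$, so $x$ lies in some $S\in\mathcal S'_{t+1}$. By (5.1), $\ell(S)>\ell(Q)$, so $y\in3S$. But then $U_t(x)V_t(y)$ contains the factor $(1+\eta_S')(1-\eta_S')=0$, a contradiction.

### Step 4. Blocks of $q$ generations

Let $q=\lceil10pp'/\varepsilon\rceil$, and define $a,\theta$ as in Section 4. Then $\theta\ge1/p-1/q$ and $1-\theta\ge1/p'-1/q$. Also $1/p-1/\alpha\ge5/q$ and $1/p'-1/\beta\ge5/q$. Hence
$$\frac1\alpha+\frac1q\le\frac1p-\frac4q\le\frac\theta a,\qquad\frac1\beta+\frac1q\le\frac1{p'}-\frac4q\le\frac{1-\theta}a.\tag{5.6}$$

For $j\ge0$, let $\pi_j=2^{j-N/q}$ on $\Omega_{jq}$ and $\pi_j=0$ elsewhere. Then $\pi_j\le1$ and $\sum_j\pi_j\le2$. For $jq\le t<(j+1)q$ put
$$\tilde U_t=U_t/\pi_j,\qquad \tilde V_t=V_t/\pi_j,$$
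with value $0$ where $\pi_j=0$. We check the hypothesis of Lemma 3 for these $q$ pairs, up to a constant.

Let $Q$ be a cube with $I(Q)\ne\emptyset$, and let $\tau=\min I(Q)$. By (5.5), and by (5.2) applied to $25Q$, we have $\langle\Sigma_\tau\rangle_Q\le C$. For $t\ge\tau$ we have $h_t\le2^{\tau-t}\Sigma_\tau$. Since $h_{N(x)}(x)\ge1$, we also have $2^{N-t}\le2^{N-\tau}\le\Sigma_\tau$ a.e. on $\Omega_t$. By (5.4),
$$|\tilde U_t|\le2\cdot2^{(N-t)/q}|U_t|\le C\,2^{(\tau-t)/\alpha}\,\Sigma_\tau^{1/\alpha+1/q}.$$
Since $1\le1/\theta\le\alpha\le2p$, summing the geometric series gives
$$\sum_{t\in I(Q)}|\tilde U_t|^{1/\theta}\le C\,\Sigma_\tau^{(1/\alpha+1/q)/\theta}.$$
By (5.6) the last exponent is at most $1/a$. So the $L^a$ average of the left side over $Q$ is at most $C$. The same argument, with $\beta$ and $1-\theta$, handles $\tilde V_t$.

Lemma 3 and Hölder's inequality in $j$ now give
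$$\Big|\sum_t(T(V_tf),U_tg)\Big|\le C\varphi(Cq)\sum_j\|\pi_jf\|_p\|\pi_jg\|_{p'}\le2C\varphi(Cq)\|f\|_p\|g\|_{p'}.$$
Inserting this in (5.3) proves Theorem B. ∎

## 6. Proof of Theorem C

**(i)** Put $A=W^{1/p}$. By John's theorem there are positive definite reducing matrices $A_Q,A_Q'$ with
$$|A_Qe|\approx\langle Ae\rangle_{p,Q},\qquad |A_Q'e|\approx\langle A^{-1}e\rangle_{p',Q}\qquad(e\in\mathbb C^d).$$
Applying these relations to columns and taking adjoints, we find
$$\langle AA_Q^{-1}\rangle_{p,Q}\approx1,\qquad\langle A_QA^{-1}\rangle_{p',Q}\approx\|A_QA_Q'\|\approx\langle AA_Q'\rangle_{p,Q}\le C[W]_{A_p}^{1/p}.$$
Let
$$\xi_Q=1+\|AA_Q^{-1}\|,\qquad \zeta_Q=1+\|A_QA^{-1}\|,\qquad \varepsilon=2^{-n-1}/(W).$$
Apply (F3) to the columns of $AA_Q^{-1}$ and of $A^{-1}A_Q$. This gives
$$\langle\xi_Q\rangle_{(1+\varepsilon)p,Q}\le C,\qquad\langle\zeta_Q\rangle_{(1+\varepsilon)p',Q}\le C[W]_{A_p}^{1/p}.\tag{6.1}$$

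Each entry $m$ of $A(x)A(y)^{-1}$ is a sum of $d$ products and is bounded by $\xi_Q(x)\zeta_Q(y)$. So $[m]_{p,\varepsilon}\le C[W]_{A_p}^{1/p}$. Theorem B, applied to each entry, proves (i) for $k=0$ and all compactly supported functions in $L^p(W)$.

For $k\ge1$, apply this result to $T^k_b$. By (1.1), that operator satisfies (H) with the function $t\mapsto C^kk!\,t^k\varphi(Ct)\|b\|_{BMO}^k$.

**(ii)** We use the block weight of [IPT]. If $\|B\|_{W_0,W_1}=0$, then $B$ is constant and there is nothing to prove. Otherwise we may rescale $B$ so that $\|B\|_{W_0,W_1}=K^{1/p}$. Put $A_i=W_i^{1/p}$ and
$$\Phi=\begin{pmatrix}A_1&A_1B\\0&A_0\end{pmatrix},\qquad W=(\Phi^*\Phi)^{p/2}.$$
Then $\Phi$ is a unitary matrix times $W^{1/p}$, and
$$\Phi(x)\Phi(y)^{-1}=\begin{pmatrix}A_1(x)A_1(y)^{-1}&A_1(x)(B(x)-B(y))A_0(y)^{-1}\\0&A_0(x)A_0(y)^{-1}\end{pmatrix}.\tag{6.2}$$
Hence $[W]_{A_p}\le3^pK$.

For $F=(-Bf,f)$ we have $\Phi F=(0,A_0f)$ and $\Phi\,TF=(A_1[B,T]f,\ A_0Tf)$. By (i),
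$$\|[B,T]f\|_{L^p(W_1)}\le CK^{1/p}\varphi\big(CK^{\max\{1,1/(p-1)\}}\big)\|f\|_{L^p(W_0)}.$$
In view of the normalization of $B$, this is (ii).

**(iii)** Take $T=H$ and $\varphi(t)=Ct$. By [DPTV], for every large $K$ there is a $2\times2$ weight $W$ on $\mathbb R$ with $[W]_{A_2}\le K$ and $\|H\|_{L^2(W)}\ge cK^{3/2}$. This proves the claim about (i).

For (ii), take the Cholesky factorization $W=\Phi^*\Phi$ of this weight. Then $\Phi$ has the form above, with scalar $W_0,W_1,B$. By (6.2),
$$[W_0]_{A_2}\le K,\qquad [W_1]_{A_2}\le K,\qquad \|B\|_{W_0,W_1}\le K^{1/2}.$$
The diagonal entries of $\Phi H\Phi^{-1}$ have norm at most $CK$ on $L^2$. Its remaining entry is $A_1[B,H]A_0^{-1}$. Therefore, for large $K$,
$$\|[B,H]\|_{L^2(W_0)\to L^2(W_1)}\ge\tfrac c2K^{3/2}\ge\tfrac c2K\,\|B\|_{W_0,W_1}.\qquad∎$$

## 7. Proof of Theorem D

The stopping sets of Section 5 are not available here. Instead we represent $L^p(W)$ inside a space of *scalar* functions of $(x,e)\in\mathbb R^n\times\mathbb C^d$, and run Rubio de Francia's algorithm in that space. Constants may depend on $n,d,p,K$.

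Let $A=W^{1/p}$. Let $s>1$ be close to $1$, as specified below, and put $\gamma=(2d+1)/s'$. For an invertible matrix $Z$ define
$$\omega_Z(e)=|\det Z|^{-2/s'}(1+|Ze|)^{1+\gamma}.$$
With Lebesgue measure $de$ on $\mathbb C^d$, define
$$\|h\|_{X}=\Big\|\,\|\omega_{A(x)}h(x,\cdot)\|_{L^s(de)}\Big\|_{L^p(dx)},\qquad \|h\|_{X'}=\Big\|\,\|h(x,\cdot)/\omega_{A(x)}\|_{L^{s'}(de)}\Big\|_{L^{p'}(dx)}.$$

**Lemma 4.** For a suitable $s=s(n,d,p,K)$, the strong maximal operator $M^*$, acting in $x$, is bounded on $X$ and on $X'$ with norm at most $\Lambda=\Lambda(n,d,p,K)$.

*Proof.* An $A_p^*$ weight is an $A_p$ weight in each variable, with characteristic at most $CK$, for almost every value of the other variables; see [DKPS, V]. Indeed, the characteristic is comparable to the $p$th power of the supremum of the norms of the averaging operators. One tests the average over $Q\times R$ on $f\otimes1_R$, for $Q$ and $f$ in countable dense families, and shrinks $R$ to a Lebesgue point.

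The operator $M^*$ is dominated by the composition of the maximal operators in the separate variables. By Fubini's theorem, it therefore suffices to treat one parameter.

With $\xi_Q,\zeta_Q$ as in Section 6, put $\tilde\xi_Q=\xi_Q(\xi_Q\zeta_Q)^\gamma$ and $\tilde\zeta_Q=\zeta_Q(\xi_Q\zeta_Q)^\gamma$. Since $|\det Z|\le\|Z\|^d$,
$$\omega_{A(x)}\le\tilde\xi_Q(x)\,\omega_{A_Q},\qquad\omega_{A_Q}\le\tilde\zeta_Q(x)\,\omega_{A(x)}.\tag{7.1}$$
The estimates (6.1) hold with some $\varepsilon>0$ depending only on $n,d,p,K$. They imply $\langle\xi_Q\zeta_Q\rangle_Q\le C$. Let $\alpha=(1+\varepsilon/2)p$ and $\beta=(1+\varepsilon/2)p'$. If $\gamma$ is small enough, Hölder's inequality gives
$$\langle\tilde\xi_Q\rangle_{\alpha,Q}+\langle\tilde\zeta_Q\rangle_{\beta,Q}\le C.\tag{7.2}$$
This fixes $s$.

We now adapt the stopping argument of Hänninen and Lorist [HL]. Let $0\le h\in X$ and $\bar h(x)=\|\omega_{A(x)}h(x,\cdot)\|_s$. By the usual reduction to finitely many dyadic grids and monotone convergence, it suffices to bound $M_Qh$. Here $M_Q$ is the maximal operator over the dyadic subcubes of $Q$ with side length at least some fixed $\ell_0$.

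Let $\{Q'\}$ be the maximal cubes among these for which
$$\Big\|\omega_{A_Q}\max_{Q'\subset P\subset Q}\langle h\rangle_P\Big\|_s>\Gamma\langle\tilde\zeta_Q\bar h\rangle_Q,$$
where $P$ is dyadic and averages are taken in $x$. By (7.1) and the weak type inequality in (F2), $\sum|Q'|\le|Q|/2$ if $\Gamma=\Gamma(n,s)$ is large. By maximality and (7.1), for $x\in Q$,
$$\|\omega_{A(x)}M_Qh(x,\cdot)\|_s\le\Gamma\tilde\xi_Q(x)\langle\tilde\zeta_Q\bar h\rangle_Q+\sum_{Q'}1_{Q'}(x)\|\omega_{A(x)}M_{Q'}h(x,\cdot)\|_s .$$
Iteration produces a finite family $\mathcal F$ of cubes $P$ that have pairwise disjoint subsets of measure at least $|P|/2$. Integrating against $0\le\phi\in L^{p'}$ and using (7.2), we obtain the bound
$$\Gamma\sum_{P\in\mathcal F}\langle\tilde\zeta_P\bar h\rangle_P\langle\tilde\xi_P\phi\rangle_P|P|\le C\int M_{\beta'}\bar h\;M_{\alpha'}\phi\le C\|\bar h\|_p\|\phi\|_{p'},$$
because $\beta'<p$ and $\alpha'<p'$. This proves boundedness on $X$.

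The argument used only (7.1) and (7.2). These conditions are invariant under the exchange $(p,s,\omega,\tilde\xi,\tilde\zeta)\leftrightarrow(p',s',1/\omega,\tilde\zeta,\tilde\xi)$. So the same proof applies to $X'$. ∎

**Proof of the theorem.** Let $f,g\in L_c^\infty(\mathbb R^n;\mathbb C^d)$, and suppose first that $A$ and $A^{-1}$ are bounded on $\{f\ne0\}$. With the Hermitian product of $\mathbb C^d$, set
$$f_e(x)=c_d|\det A(x)|^2\,\langle A(x)f(x),A(x)e\rangle\,1_{\{|A(x)e|\le1\}},\qquad g_e(x)=\langle e,g(x)\rangle .$$
For the right constant $c_d$, the substitution $z=A(x)e$ shows that
$$f(x)=\int_{\mathbb C^d}f_e(x)\,e\,de,\qquad\|(f_e)\|_X\le C\|Af\|_p,\qquad\|(g_e)\|_{X'}\le C\|A^{-1}g\|_{p'}.$$
The last bound uses $|g_e|\le|Ae|\,|A^{-1}g|$ and $\int_{\mathbb C^d}(1+|z|)^{-2d-1}dz<\infty$. The function $f_e(x)$ is bounded and compactly supported in $(x,e)$, and $T$ is bounded on $L^2$. Hence
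$$\int\langle Tf,g\rangle\,dx=\int(Tf_e,g_e)\,de.$$

Define
$$F_e=\sum_{j\ge0}(2\Lambda)^{-j}(M^*)^j|f_e|,\qquad G_e=\sum_{j\ge0}(2\Lambda)^{-j}(M^*)^j|g_e|.$$
By Lemma 4, $\|(F_e)\|_X\le2\|(f_e)\|_X$ and $\|(G_e)\|_{X'}\le2\|(g_e)\|_{X'}$. Moreover $M^*F_e\le2\Lambda F_e$ and $M^*G_e\le2\Lambda G_e$.

Consequently, for a.e. $e$ such that $f_e\neq0$ and $g_e\neq0$, the scalar weight $G_e/F_e$ has $A_2^*$ characteristic at most $4\Lambda^2$. The hypothesis gives
$$|(Tf_e,g_e)|\le\varphi(4\Lambda^2)\int F_eG_e\,dx .$$
Integrating in $e$ and using Hölder's inequality, we obtain
$$\Big|\int\langle Tf,g\rangle\,dx\Big|\le C\varphi(4\Lambda^2)\|Af\|_p\|A^{-1}g\|_{p'}.$$
By duality, $\|Tf\|_{L^p(W)}\le C\varphi(4\Lambda^2)\|f\|_{L^p(W)}$.

Since $A_p^*\subset A_p$, (6.1) shows that every compactly supported $f\in L^p(W)$ lies in $L^t$ for some $t>1$. The bound therefore extends to all such $f$, by truncation and Fatou's lemma. The commutator estimate follows from the block weight in the proof of C(ii), because (6.2) is a pointwise identity and applies equally to rectangles. ∎
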